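\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\OGr}{\mathbf{OGr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Univ}{Univ}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\HHH}{H}

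\title{Fano manifolds of Picard number one\\ with linear varieties of minimal rational tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Hwang predicts that, on a Fano manifold of Picard number one other than projective space, a variety of minimal rational tangents of positive dimension is never a union of linear subspaces. We disprove it: for every $p\ge1$, the $p$-planes of a general intersection of two quadrics in $\PP^{3p+5}$ form such a manifold, whose variety of minimal rational tangents consists of four disjoint copies of $\PP^p$. We then use spinor and exceptional homogeneous varieties to show that the possible numbers of components in a counterexample are exactly the integers $d\ge3$. As an application we also obtain varieties of minimal rational tangents that are reducible and non-linear.
\end{abstract}

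\section{Introduction}

Through a general point $x$ of a Fano manifold $X$ there pass rational curves of minimal degree. Their tangent directions form a subvariety $\cC_x\subset\PP(T_xX)$, the variety of minimal rational tangents (VMRT). Hwang and Mok have shown that when $X$ has Picard number one, the projective geometry of $\cC_x$ governs much of the geometry of $X$; see the surveys \cite{Hw01,Hw14}.

Several of their main results need a hypothesis on $\cC_x$. The Cartan--Fubini extension theorem \cite{HM01,HM04} requires it to be non-linear. The rigidity of surjective morphisms onto $X$ is proved in \cite{Hw09} when it is non-linear or finite. This leaves out the case where $\cC_x$ is a union of linear subspaces of positive dimension, which was studied in \cite{Ar06,Hw07}. Hwang's conjecture (see \cite{Hw07,Hw09}) is that in Picard number one this happens only for projective space. A related question asks whether $\cC_x$ is irreducible as soon as it has positive dimension (see \cite{Hw01,KK04}). The linear case remains an obstacle in recent work, for instance on contact manifolds \cite{Fu26}.

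The first aim of this paper is to answer both problems in the negative. The smallest of our counterexamples is the variety of lines on a general intersection of two quadrics in $\PP^8$. It is a Fano eightfold of Picard number one and index three. It has only one family of minimal rational curves, and its VMRT is the disjoint union of four lines. More generally, we obtain linear VMRTs of every dimension $p\ge1$ (Theorem \ref{thm:ci}), and disjoint unions of four smooth quadrics of every positive dimension (Proposition \ref{prop:quadrics}). All the linear examples are zero loci of sections of homogeneous vector bundles, and they parametrize $p$-planes in a projective variety $Y$. The first Chern class of the bundle, which controls the canonical bundle of the zero locus, also counts the conditions for a $p$-plane of $Y$ to extend to a $(p+1)$-plane. When the index is exactly $p+2$, a general $p$-plane has finitely many extensions, and each of them contributes a linear component to the VMRT.

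Our second aim is to find how many components a counterexample can have. One or two are impossible. We show that every $d\ge3$ occurs, by taking for $Y$ a linear section of a spinor variety (Theorem \ref{thm:all-d}). The groups $E_6$, $E_7$ and $E_8$ give examples with three components of dimension two, three and four.

The closest earlier work is that of Debarre and Manivel \cite{DM98} on linear spaces in complete intersections. They computed the canonical bundle and the Picard number of these parameter spaces, and proved that they are covered by lines in an explicit range. Our Grassmannian examples lie on the boundary of that range. The varieties themselves are therefore classical; what is new here is the determination of their minimal rational tangents, and its consequences. For the other homogeneous spaces we use the description of their linear subspaces by Landsberg and Manivel \cite{LM03}, and a Lefschetz argument of Sommese \cite{So78}.

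Section \ref{sec:general} recalls what we need about minimal rational curves, excludes VMRTs with two components, and proves the general criterion, Theorem \ref{thm:criterion}. Section \ref{sec:grass} applies it to Grassmannians. Section \ref{sec:lie} treats the spinor and exceptional types, and ends with two questions.

\section{Minimal rational tangents of zero loci}
\label{sec:general}

In this section we compute the VMRT of certain zero loci in homogeneous spaces. We work over $\CC$. We write $\PP(V)$ for the space of lines in a vector space $V$, and $\Gr(j,V)$ for the Grassmannian of $j$-dimensional subspaces. Its tautological subbundle is $\cU$ and its Pl\"ucker class is $H$.

\subsection{A reminder on minimal rational curves}

Let $X$ be a Fano manifold of dimension $n$. An irreducible component $\cK$ of the normalized space of rational curves on $X$ carries a universal $\PP^1$-bundle $\Univ\to\cK$, with an evaluation map $\ev:\Univ\to X$. We set $\cK_x=\ev^{-1}(x)$.

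\begin{definition}
The family $\cK$ is \emph{minimal} if $\cK_x$ is non-empty and proper for a general $x\in X$. Its \emph{VMRT} at such a point is the closure $\cC_x\subset\PP(T_xX)$ of the set of tangent directions of its members at $x$. The VMRT is \emph{linear} if all its irreducible components are linear subspaces.
\end{definition}

For instance, any family of lines that covers an embedded Fano manifold is minimal. We will use the following facts, in which $\cK$ is a minimal family and $C$ is one of its members.

\begin{enumerate}
\item[(F1)] Every rational curve through a general point of $X$ is free. The map $\ev$ is smooth along free curves. The rational curves through a fixed point form, near a free curve $C'$, a smooth family of dimension $-K_X\cdot C'-2$ \cite[\S II.3]{Ko96}.
\item[(F2)] For $x$ general, $\cK_x$ is the normalization of $\cC_x$ \cite{Ke02,HM04}. In particular $\cK_x$ and $\cC_x$ have the same number of irreducible components.
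\item[(F3)] We have $-K_X\cdot C\le n+1$, with equality only if $X\simeq\PP^n$ \cite{CMSB02}.
\item[(F4)] If $\cC_x$ is a single linear subspace of dimension $p$, then a dense open subset of $X$ is a $\PP^{p+1}$-bundle \cite[\S3]{Ar06}, \cite[\S2]{Hw07}. If $X$ has Picard number one, the base must be a point, so $X\simeq\PP^n$.
\end{enumerate}

\subsection{The number of components}

The next statement is proved by a ramification argument of the kind used by Hwang and Mok for finite VMRTs \cite{HM03}.

\begin{proposition}
\label{prop:not-two}
The VMRT of a minimal family on a Fano manifold of Picard number one never has exactly two irreducible components.
\end{proposition}

\begin{proof}
Let $X'$ be the normalization of $X$ in the algebraic closure of $\CC(X)$ inside $\CC(\Univ)$. Since $\Univ$ is normal, $\ev$ factors through the finite morphism $\pi:X'\to X$. By (F2), the degree of $\pi$ is the number of components of $\cC_x$.

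Suppose that this degree is two. As $X$ is smooth and simply connected, $\pi$ is branched along a non-zero effective divisor $B$. This divisor is ample, so a free member of $\cK$ meets it at some point $b$. By (F1), $\ev$ has a local analytic section near $b$, and therefore so does $\pi$. Since $X'$ is normal, the image of this section is open, and $\pi$ is \'etale at a point over $b$. A double cover with this property is not branched at $b$, a contradiction.
\end{proof}

Together with (F4), this gives:

\begin{corollary}
\label{cor:three}
On a Fano manifold of Picard number one other than projective space, a linear VMRT has at least three irreducible components.
\end{corollary}

\subsection{Lines on varieties of linear spaces}

Fix $p\ge1$. For a closed subset $Y\subset\PP(V)$, let $F_p(Y)\subset\Gr(p+1,V)$ be the variety of $p$-planes contained in $Y$. For $U\in F_p(Y)$, the $(p+1)$-planes of $Y$ containing $\PP(U)$ are parametrized by
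\[
Z_U(Y)=\{[w]\in\PP(V/U)\ :\ \PP(U+\CC w)\subset Y\}.
\]
We identify the tangent space to the Grassmannian at $U$ with $U^*\otimes V/U$.

\begin{lemma}
\label{lem:lines}
Let $F$ be a union of connected components of $F_p(Y)$, and let $U\in F$. The lines of $F$ through $U$ are parametrized by $\PP(U^*)\times Z_U(Y)$. The tangent direction of the line $([\varphi],[w])$ is $[\varphi\otimes w]$.
\end{lemma}

\begin{proof}
A line of the Grassmannian through $U$ is the pencil of subspaces lying between a hyperplane $\ker\varphi\subset U$ and a space $U'=U+\CC w$. Its tangent direction at $U$ is $[\varphi\otimes w]$. The union of the members of the pencil is $U'$, so the line lies in $F_p(Y)$ if and only if $\PP(U')\subset Y$. In that case it lies in $F$, because it is connected.
\end{proof}

\subsection{The canonical bundle and the VMRT of a zero locus}
\label{sec:setting}

We now fix the following data.
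\begin{itemize}
\item A connected algebraic group $G$ acting linearly on $V$, and a closed $G$-stable subvariety $Y_0\subset\PP(V)$.
\item A connected component $M$ of $F_p(Y_0)$ which is a single $G$-orbit, with $\Pic(M)=\ZZ H$. We assume that $Z_U(Y_0)$ is irreducible for $U\in M$, and we denote by $z$ its dimension and by $\delta$ its degree.
\item Positive integers $e_1,\dots,e_s$ such that
\begin{equation}
\label{eq:balance}
\sum_{i=1}^s\binom{e_i+p}{p+1}=z.
\end{equation}
\end{itemize}
Let $f=(f_1,\dots,f_s)$ be a general element of $\Gamma=\bigoplus_i\Sym^{e_i}V^*$, and set
\begin{gather*}
Y=Y_0\cap\{f=0\},\qquad X=M\cap F_p(Y),\\
X^+=\{U'\in F_{p+1}(Y)\ :\ U'\text{ contains a member of }M\}.
\end{gather*}
Finally, let
\begin{equation}
\label{eq:d}
d=\delta\cdot\prod_{i=1}^s\prod_{j=1}^{e_i}j^{\binom{e_i-j+p}{p}}.
\end{equation}

\begin{theorem}
\label{thm:criterion}
Suppose that $X$ is non-empty and connected. Then:
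\begin{enumerate}
\item $X$ is smooth of dimension $\dim M-\sum_i\binom{e_i+p}{p}$, and $-K_X=(p+2)H$;
\item the tangent directions of the lines of $X$ through a general point form $d$ pairwise disjoint linear subspaces of dimension $p$;
\item these lines sweep out $d$ linear subspaces $\PP^{p+1}\subset X$ with trivial normal bundle;
\item if $b_2(X)=1$, then $\Pic(X)=\ZZ H$. If moreover $X^+$ is irreducible, or if $2\le d\le5$, then exactly one family of lines covers $X$, and its VMRT is the union described in \textup{(2)}.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma \ref{lem:lines}, the lines of $M$ through a point form a family of dimension $p+z$. They are free, since $M$ is homogeneous. Hence $-K_M=(p+z+2)H$.

The variety $X$ is the zero locus of the section of $E=\bigoplus_i\Sym^{e_i}\cU^*$ defined by $f$. As $E$ is generated by $\Gamma$, this zero locus is smooth of the expected dimension. The bundle $\Sym^e\cU^*$ has rank $\binom{e+p}{p}$ and first Chern class
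\[
\frac{e}{p+1}\binom{e+p}{p}H=\binom{e+p}{p+1}H.
\]
Thus $c_1(E)=zH$ by \eqref{eq:balance}, and adjunction gives $-K_X=(p+2)H$.

(2) Fix $U\in M$ and a splitting $V=U\oplus V/U$. A form $g$ of degree $e$ vanishing on $U$ decomposes as
\[
g=g_1+\dots+g_e,\qquad g_j\in\Sym^{e-j}U^*\otimes\Sym^j(V/U)^*,
\]
where the $g_j$ are arbitrary. It vanishes on $U+\CC w$ if and only if $g_j(\,\cdot\,,w)=0$ for all $j$. For each $j$, this amounts to $\binom{e-j+p}{p}$ equations of degree $j$ in $w$. The total number of equations is
\[
\sum_{j=1}^e\binom{e-j+p}{p}=\binom{e+p}{p+1}.
\]
So if $f$ is general among the elements of $\Gamma$ vanishing on $U$, then by \eqref{eq:balance} the set $Z_U(Y)$ is cut out in $Z_U(Y_0)$ by $z$ general hypersurfaces. By the theorems of Bertini and B\'ezout, it consists of exactly $d$ points.

The pairs $(U,f)\in M\times\Gamma$ with $f|_U=0$ form a vector bundle $I$ over $M$. Those for which $Z_U(Y)$ has exactly $d$ points form a constructible subset, which is dense in every fibre and therefore contains a dense open subset of $I$. The fibre of $I\to\Gamma$ over a general $f$ is the irreducible variety $X$. It follows that for $f$ general and $U$ general in $X$, we have $Z_U(Y)=\{[w_1],\dots,[w_d]\}$.

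Now $X$ is a union of connected components of $F_p(Y)$. By Lemma \ref{lem:lines}, the tangent directions of its lines through $U$ form the set
\[
\PP(U^*\otimes w_1)\cup\dots\cup\PP(U^*\otimes w_d).
\]
These subspaces have dimension $p$. They are disjoint because no two of the $w_i$ are proportional.

(3) The lines corresponding to $w_i$ sweep out $P_i=\Gr(p+1,U+\CC w_i)\simeq\PP^{p+1}$. By (1), the normal bundle of $P_i$ in $X$ has degree zero on lines. On the lines through $U$ it is globally generated, by (F1), hence trivial. A vector bundle on a projective space which is trivial on all the lines through one point is trivial \cite[Theorem I.3.2.1]{OSS80}.

(4) The Picard group of a Fano manifold is torsion free, and $H$ has degree one on a line. This proves the first claim. The lines of $X$ are parametrized by a Grassmann bundle over $X^+$, so they form a single family when $X^+$ is irreducible.

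In general, a free line belongs to only one family. The covering families of lines therefore partition the $d$ components of (2) among themselves. If $d\ge2$, then $X$ is not a projective space, and each family receives at least three components by Corollary \ref{cor:three}. If also $d\le5$, there is room for only one family.
\end{proof}

It remains to find data for which $X$ is connected with $b_2(X)=1$. This is the purpose of the next two sections, whose main examples are listed in Table \ref{table}.

\begin{table}[ht]
\centering
\caption{Fano manifolds $X$ with $\Pic(X)=\ZZ$, index $p+2$, and VMRT the disjoint union of $d$ copies of $\PP^p$}
\label{table}
\medskip
\begin{tabular}{llcccc}
\toprule
$Y_0$ & Equations of $Y$ & $p$ & $\dim X$ & $d$ & Section\\
\midrule
$\PP^{3p+5}$ & two quadrics & $\ge1$ & $(p+1)(p+3)$ & $4$ & \ref{sec:ci}\\
$\PP^8$ & one cubic & $1$ & $10$ & $12$ & \ref{sec:ci}\\
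$D_{d+2}/P_{d+2}$ & $d$ hyperplanes & $1$ & $d(d+3)/2$ & $\ge3$ & \ref{sec:D}\\
$E_6/P_6$ & three hyperplanes & $2$ & $20$ & $3$ & \ref{sec:E}\\
$E_7/P_7$ & three hyperplanes & $3$ & $41$ & $3$ & \ref{sec:E}\\
$E_8/P_8$ & three hyperplanes & $4$ & $91$ & $3$ & \ref{sec:E}\\
\bottomrule
\end{tabular}
\end{table}

\section{Zero loci in Grassmannians}
\label{sec:grass}

Here we take $Y_0=\PP(V)=\PP^N$. Then $M=\Gr(p+1,V)$ and $Z_U(Y_0)=\PP(V/U)$, so that $z=N-p-1$ and $\delta=1$.

\subsection{Complete intersections}
\label{sec:ci}

For a multidegree $(e_1,\dots,e_s)$ and an integer $k\ge1$, set
\[
\nu(k)=(k+1)(N-k)-\sum_i\binom{e_i+k}{k},\qquad \nu_-(k)=\min\{\nu(k),\,N-2k-s\}.
\]

\begin{theorem}[{\cite[Th\'eor\`eme 2.1, Corollaire 3.5]{DM98}}]
\label{thm:DM}
Let $Y\subset\PP^N$ be a general complete intersection of multidegree $(e_1,\dots,e_s)$. If $\nu_-(k)>0$, then $F_k(Y)$ is non-empty, smooth and connected, of dimension $\nu(k)$. If $\nu_-(k)\ge3$, it has Picard number one.
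\end{theorem}

\begin{theorem}
\label{thm:ci}
Let $p\ge1$, and let $(e_1,\dots,e_s)\neq(2)$ be a multidegree with all $e_i\ge2$. Set
\[
N=p+1+\sum_{i=1}^s\binom{e_i+p}{p+1},
\]
and let $Y\subset\PP^N$ be a general complete intersection of this multidegree. Then $X=F_p(Y)$ is a Fano manifold of Picard number one and index $p+2$, which is not a projective space. Its lines form a minimal family, whose VMRT is the disjoint union of $d\ge4$ linear subspaces of dimension $p$. Here $d$ is given by \eqref{eq:d} with $\delta=1$.
\end{theorem}

\begin{proof}
Condition \eqref{eq:balance} holds by the choice of $N$. Each term in it is at least $p+2$, and a term with $e_i\ge3$ is at least $\binom{p+3}{2}\ge2(p+2)$. Hence
\[
z\ge s(p+2)\qquad\text{and}\qquad z\ge2(p+2).
\]
It follows that $z-s\ge\frac{p+1}{p+2}\,z\ge2(p+1)$, and so
\[
N-2p-s=z-s-p+1\ge p+3.
\]
Since $\binom{e_i+p}{p}=\frac{p+1}{e_i}\binom{e_i+p}{p+1}$ and $e_i\ge2$, we also have
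\[
\nu(p)\ge(p+1)(z+1)-\frac{p+1}{2}\,z\ge(p+1)(p+3).
\]
Thus $\nu_-(p)\ge4$. By Theorem \ref{thm:DM}, $X$ is connected and has Picard number one. As $X$ is Fano, this means that $b_2(X)=1$.

Next, Pascal's rule gives $\nu(p+1)=\nu(p)-(p+1)>0$, and $N-2(p+1)-s\ge p+1>0$. So $X^+=F_{p+1}(Y)$ is smooth and connected, hence irreducible, and Theorem \ref{thm:criterion} applies. Finally, $d\ge4$ by \eqref{eq:d}. In particular $X$ is not a projective space.
\end{proof}

This disproves Hwang's conjecture for every value $p\ge1$ of the dimension of the VMRT.

\begin{example}
\label{ex:two}
Take two quadrics, so that $N=3p+5$ and $\dim X=(p+1)(p+3)$. Let $q_0,q_1$ be their equations, and use the same letters for the associated bilinear forms. The set $Z_U(Y)\subset\PP(V/U)=\PP^{2p+4}$ is defined by
\[
q_0(U,w)=q_1(U,w)=0,\qquad q_0(w,w)=q_1(w,w)=0.
\]
For $U$ general, the $2p+2$ linear equations define a plane, in which the two quadratic equations define four points. The VMRT is the image of $\PP^p\times\{\text{four points}\}$ under the Segre embedding of $\PP^p\times\PP^2$.
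\end{example}

\begin{example}
For $p=1$ and a single cubic we get $N=8$. The variety of lines on a general cubic sevenfold is a Fano tenfold of index three, and its VMRT consists of $2^2\cdot3=12$ disjoint lines.
\end{example}

\subsection{Two quadrics in $\PP^8$}

A Fano manifold may carry minimal families of different degrees. One could therefore weaken the conjecture, and ask only that \emph{some} minimal family have a non-linear or finite VMRT. This version is false too.

\begin{proposition}
\label{prop:unique}
Let $X$ be the variety of lines on a general intersection $Y\subset\PP^8$ of two quadrics. Then the lines of $X$ form its only minimal family.
\end{proposition}

\begin{proof}
We have $\dim X=8$, $-K_X=3H$ and $X\not\simeq\PP^8$. By (F3), the members of a minimal family are lines or smooth conics, and we must exclude the conics.

Let $U\in X$ be general, and let $\Pi_1,\dots,\Pi_4$ be the planes of $Y$ containing the line $\ell=\PP(U)$. By (F1), the space $\cH$ of smooth conics of $X$ through $U$ is smooth of pure dimension four. A free conic belongs to only one family, so a minimal family of conics would give a \emph{proper} connected component $T$ of $\cH$.

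For $C\in\cH$, let $W_C\subset V$ be the span of the subspaces parametrized by $C$. Then $3\le\dim W_C\le h^0(C,\cU^*)=4$. If $\dim W_C=3$, the lines of $Y$ parametrized by $C$ sweep out the plane $\PP(W_C)$, which is then one of the $\Pi_i$. The smooth conics through $U$ in the dual plane $\Pi_i^*\subset X$ form an irreducible affine variety of dimension four, closed in $\cH$. This variety is a connected component of $\cH$, and it is not proper. Hence $\dim W_C=4$ for every $C\in T$.

For $C\in T$, the lines parametrized by $C$ sweep out an irreducible surface $S_C\subset Y$ of degree at most two. It spans $\PP(W_C)$, so it is an irreducible quadric. Let $(q_t)_{t\in\PP^1}$ be the pencil of quadrics defining $Y$. The restrictions of the $q_t$ to $W_C$ are multiples of the equation of $S_C$. They are not all zero, since only four planes of $Y$ contain $\ell$. Therefore exactly one $q_t$ vanishes on $W_C$, and $S_C=Y\cap\PP(W_C)$. We obtain a morphism
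\[
\psi:T\longrightarrow\Sigma=\{(t,W)\in\PP^1\times\Gr(4,V)\ :\ U\subset W,\ q_t|_W=0\}.
\]
It is injective, because $C$ is the ruling of $S_C$ that contains $\ell$.

We claim that $\Sigma$ is irreducible of dimension four. Since $Y$ is smooth, each $q_t$ has corank at most one, and its kernel meets $U$ trivially. So $q_t$ induces a form of corank at most one on the five-dimensional space $U^{\perp_t}/U$. The fibre of $\Sigma$ over $t$ is the variety of lines on the corresponding quadric threefold. It has dimension three for all $t$, and it is irreducible for general $t$. On the other hand, $\Sigma$ is the zero locus of a section of a rank three bundle on a Grassmann bundle of dimension seven over $\PP^1$. Each of its components thus has dimension at least four, and so dominates $\PP^1$. The claim follows.

As $T$ is proper of dimension four, $\psi$ is surjective. Now let $\PP(W)$ be the three-dimensional span of $\Pi_1$ and $\Pi_2$. The restrictions of the $q_t$ to $W$ are multiples of the equation of $\Pi_1\cup\Pi_2$, so $(t,W)\in\Sigma$ for some $t$. But $Y\cap\PP(W)$ contains a plane, and is therefore not an irreducible quadric. This contradicts the surjectivity of $\psi$.
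\end{proof}

\subsection{Reducible VMRTs that are not linear}

The irreducibility of the VMRT also fails under the non-linearity hypothesis.

\begin{proposition}
\label{prop:quadrics}
For every $q\ge1$, there is a Fano manifold of Picard number one with a minimal family whose VMRT is the disjoint union of four smooth quadrics of dimension $q$.
\end{proposition}

\begin{proof}
Let $X$ be as in Example \ref{ex:two}, with $p=q+2$. Let $X_1=X\cap Q$, where $Q$ is a general quadric in the Pl\"ucker space. By adjunction and the Lefschetz hyperplane theorem, $-K_{X_1}=pH$ and $\Pic(X_1)=\ZZ H$.

For a general $x\in X$, a general quadric through $x$ meets each of the four subspaces $P_i\simeq\PP^{p+1}$ of Theorem \ref{thm:criterion}(3) in a smooth quadric of dimension $p$. The variety of pairs $(x,Q)$ with $x\in X\cap Q$ is irreducible, so the same holds for $Q$ general and $x$ general in $X_1$. The lines of $X_1$ through $x$ are the lines through $x$ on these four quadrics. Their tangent directions form one smooth quadric of dimension $p-2=q$ inside each of the four disjoint components of the VMRT of $X$.

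It remains to see that all these lines belong to a single family. The points $U'\in X^+$ for which $Q\cap\Gr(p+1,U')$ is a smooth quadric form an open subset of the irreducible variety $X^+$. Since $p\ge3$, the variety of lines on each of these quadrics is irreducible of constant dimension. Hence their union is irreducible.
\end{proof}

\section{Zero loci of spinor and exceptional type}
\label{sec:lie}

The numbers $d$ provided by Theorem \ref{thm:ci} are all even. To reach the other values we let $Y_0$ be a homogeneous variety for which $\delta>1$, and we cut it by hyperplanes only.

\subsection{A reminder on linear spaces in homogeneous varieties}
\label{sec:reminder}

Let $G$ be a simply connected simple group of type $D$ or $E$, with the Bourbaki numbering of its simple roots. Let $\alpha$ be the trivalent node of the Dynkin diagram. Removing $\alpha$ leaves three arms, with $p$, $a$ and $b$ nodes. Denote the nodes of the first arm by $\beta_1,\dots,\beta_p$, starting from its end, and set $\beta_{p+1}=\alpha$. Let $\varpi_i$ be the fundamental weight attached to $\beta_i$. We take for $V$ the representation of highest weight $\varpi_1$, and for $Y_0=G/P_{\beta_1}$ the closed orbit in $\PP(V)$.

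We need two results from \cite[Theorems 4.8 and 4.9]{LM03}.
\begin{itemize}
\item Each $F_k(Y_0)$ is a disjoint union of closed $G$-orbits. One of the components of $F_p(Y_0)$ is $M=G/P_\alpha$. Its base point is the sum of the weight spaces of weights $\varpi_1,\varpi_2-\varpi_1,\dots,\varpi_{p+1}-\varpi_p$.
\item The tangent directions of the lines of $M$ through a point form a Segre variety $\PP^p\times\PP^a\times\PP^b$.
\end{itemize}
The weights above add up to $\varpi_{p+1}$, so $H$ generates $\Pic(M)$. By Lemma \ref{lem:lines}, the Segre variety just mentioned is also the Segre product of $\PP(U^*)$ and $Z_U(Y_0)$. Hence $Z_U(Y_0)$ is irreducible. Comparing dimensions and degrees, we get
\[
z=a+b,\qquad\delta=\binom{a+b}{a}.
\]
We are thus in the setting of Section \ref{sec:setting}, with $s=z$ and $e_1=\dots=e_s=1$. In other words $Y=Y_0\cap\PP(L)$ for a general subspace $L\subset V$ of codimension $z$, and $d=\delta$.

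\subsection{A Lefschetz theorem}

The following is a special case of Sommese's theorem on $k$-ample vector bundles \cite{So78}. We include the short proof.

\begin{lemma}
\label{lem:lefschetz}
Let $R\subset F_k(Y_0)$ be a closed $G$-orbit, and let $L\subset V$ be a subspace of codimension $c\ge1$. Set $R_L=\{U\in R:U\subset L\}$. Then the restriction map $\HHH^i(R,\QQ)\to\HHH^i(R_L,\QQ)$ is an isomorphism for
\[
i<\dim Y_0-k-c(k+1).
\]
\end{lemma}

\begin{proof}
By homogeneity, the members of $R$ through any point of $Y_0$ form a family of dimension $h=\dim R+k-\dim Y_0$. So the fibres of the natural map
\[
\phi:\PP(\cU\otimes\CC^c)\longrightarrow\PP(V\otimes\CC^c)
\]
have dimension at most $h$. The $c$ equations of $L$ define a hyperplane in the target. Let $\Omega$ be the preimage of its complement. Then $\Omega$ is a bundle over $R\setminus R_L$ whose fibres are affine spaces of dimension $c(k+1)-1$. Moreover, $\phi$ maps $\Omega$ properly to an affine space.

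The $j$-th higher direct image of $\QQ_\Omega$ is constructible. It vanishes for $j>2h$, and its support has dimension at most $\dim\Omega-j/2$. By Artin's vanishing theorem and the Leray spectral sequence,
\[
\HHH^m(R\setminus R_L,\QQ)=\HHH^m(\Omega,\QQ)=0\qquad\text{for }m>\dim R+c(k+1)-1+h.
\]
By Poincar\'e duality, $\HHH^i(R,R_L;\QQ)=0$ for $i\le\dim R-c(k+1)-h$. This bound equals $\dim Y_0-k-c(k+1)$, and the lemma follows.
\end{proof}

\begin{proposition}
\label{prop:lie}
In the situation of Section \ref{sec:reminder}, suppose that
\begin{equation}
\label{eq:pic}
\dim Y_0-p-z(p+1)\ge3,
\end{equation}
and that either $\delta\le5$ or
\begin{equation}
\label{eq:conn}
\dim Y_0-(p+1)-z(p+2)\ge1.
\end{equation}
Then $X$ is a Fano manifold of Picard number one, index $p+2$ and dimension $\dim M-z(p+1)$. It is covered by a unique family of lines, whose VMRT is the disjoint union of $\delta$ linear subspaces of dimension $p$.
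\end{proposition}

\begin{proof}
We have $X=M_L$. By \eqref{eq:pic} and Lemma \ref{lem:lefschetz}, $X$ is non-empty and connected, and $b_2(X)=1$. Since $\delta\ge2$, Theorem \ref{thm:criterion} gives the result when $\delta\le5$.

Suppose now that \eqref{eq:conn} holds. Let $M^+\subset F_{p+1}(Y_0)$ be the set of subspaces containing a member of $M$. It is closed and $G$-stable. It is also irreducible, because $M$ and $Z_U(Y_0)$ are. Hence it is a closed orbit. The variety $X^+=M^+_L$ is the zero locus of a general section of $(\cU^*)^{\oplus z}$, so it is smooth. By \eqref{eq:conn} and Lemma \ref{lem:lefschetz} it is connected. Thus $X^+$ is irreducible, and Theorem \ref{thm:criterion} applies again.
\end{proof}

\subsection{$(D_{d+2},\alpha_d)$}
\label{sec:D}

Let $d\ge3$, and choose a spin node as the first arm. Then $(p,a,b)=(1,1,d-1)$, so that $z=\delta=d$. The variety $Y_0$ is the spinor variety, of dimension $(d+1)(d+2)/2$. Its lines are parametrized by the orthogonal Grassmannian $M=\OGr(d,2d+4)$, of dimension $d(d+7)/2$.

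The left-hand side of \eqref{eq:pic} is $d(d-1)/2$, which is at least three. The left-hand side of \eqref{eq:conn} is $(d^2-3d-2)/2$, which is at least one for $d\ge4$. For $d=3$ we have $\delta\le5$. Proposition \ref{prop:lie} therefore gives:

\begin{proposition}
\label{prop:spinor}
Let $d\ge3$. The lines on a general linear section of codimension $d$ of the spinor variety $D_{d+2}/P_{d+2}$ form a Fano manifold of Picard number one, index three and dimension $d(d+3)/2$. Its VMRT is the disjoint union of $d$ lines.
\end{proposition}

Combining this with Corollary \ref{cor:three}, we obtain the complete list of possible numbers of components.

\begin{theorem}
\label{thm:all-d}
Let $d$ be a positive integer. The following are equivalent:
\begin{enumerate}
\item some Fano manifold of Picard number one, other than projective space, has a linear VMRT of positive dimension with exactly $d$ irreducible components;
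\item $d\ge3$.
\end{enumerate}
\end{theorem}

\subsection{$(E_m,\alpha_4)$}
\label{sec:E}

Let $m\in\{6,7,8\}$, and choose as the first arm the one ending at $\alpha_m$. Then $(p,a,b)=(m-4,1,2)$, so that $z=\delta=3$. For $m=6,7,8$, the variety $Y_0=E_m/P_m$ has dimension $16$, $27$, $57$, and $M=E_m/P_4$ has dimension $29$, $53$, $106$. The left-hand side of \eqref{eq:pic} equals $5$, $12$, $38$. Proposition \ref{prop:lie} now gives:

\begin{proposition}
\label{prop:E}
For $p=2,3,4$, there is a Fano manifold of Picard number one and index $p+2$, of dimension $20$, $41$, $91$ respectively, whose VMRT is the disjoint union of three linear subspaces of dimension $p$.
\end{proposition}

\begin{remark}
Since $D_5=E_5$, the ninefold obtained for $d=3$ in Proposition \ref{prop:spinor} is the member $p=1$ of this series. The series stops at $p=4$, because the next diagram is no longer of finite type. By contrast, four components occur for all $p$, by Example \ref{ex:two}.
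\end{remark}

We do not know the answers to the following questions.

\begin{question}
Let $X$ be a Fano manifold of Picard number one, other than projective space, with a linear VMRT of dimension $p\ge1$. Must $\dim X\ge8$? If the VMRT has three components, must $p\le4$?
\end{question}

\begin{thebibliography}{CMSB02}

\bibitem[Ar06]{Ar06}
C.~Araujo, \emph{Rational curves of minimal degree and characterizations of projective spaces}, Math. Ann. \textbf{335} (2006), 937--951.

\bibitem[CMSB02]{CMSB02}
K.~Cho, Y.~Miyaoka and N.~I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, in: Higher dimensional birational geometry (Kyoto, 1997), Adv. Stud. Pure Math. \textbf{35} (2002), 1--88.

\bibitem[DM98]{DM98}
O.~Debarre and L.~Manivel, \emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574; preprint version \emph{Sch\'emas de Fano}, arXiv:alg-geom/9611033.

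\bibitem[Fu26]{Fu26}
B.~Fu, \emph{The classification of Fano contact manifolds revisited}, arXiv:2611.01423.

\bibitem[Hw01]{Hw01}
J.-M. Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, in: School on Vanishing Theorems and Effective Results in Algebraic Geometry (Trieste, 2000), ICTP Lect. Notes \textbf{6} (2001), 335--393.

\bibitem[Hw07]{Hw07}
J.-M. Hwang, \emph{Deformation of holomorphic maps onto Fano manifolds of second and fourth Betti numbers 1}, Ann. Inst. Fourier \textbf{57} (2007), 815--823.

\bibitem[Hw09]{Hw09}
J.-M. Hwang, \emph{Unobstructedness of deformations of holomorphic maps onto Fano manifolds of Picard number 1}, arXiv:0908.2009.

\bibitem[Hw14]{Hw14}
J.-M. Hwang, \emph{Mori geometry meets Cartan geometry: varieties of minimal rational tangents}, Proceedings of the ICM (Seoul, 2014); arXiv:1501.04720.

\bibitem[HM01]{HM01}
J.-M. Hwang and N.~Mok, \emph{Cartan--Fubini type extension of holomorphic maps for Fano manifolds of Picard number 1}, J. Math. Pures Appl. \textbf{80} (2001), 563--575.

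\bibitem[HM03]{HM03}
J.-M. Hwang and N.~Mok, \emph{Finite morphisms onto Fano manifolds of Picard number 1 which have rational curves with trivial normal bundles}, J. Algebraic Geom. \textbf{12} (2003), 627--651.

\bibitem[HM04]{HM04}
J.-M. Hwang and N.~Mok, \emph{Birationality of the tangent map for minimal rational curves}, Asian J. Math. \textbf{8} (2004), 51--63.

\bibitem[Ke02]{Ke02}
S.~Kebekus, \emph{Families of singular rational curves}, J. Algebraic Geom. \textbf{11} (2002), 245--256.

\bibitem[KK04]{KK04}
S.~Kebekus and S.~J. Kov\'acs, \emph{Are rational curves determined by tangent vectors?}, Ann. Inst. Fourier \textbf{54} (2004), 53--79.

\bibitem[Ko96]{Ko96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) \textbf{32}, Springer, 1996.

\bibitem[LM03]{LM03}
J.~M. Landsberg and L.~Manivel, \emph{On the projective geometry of rational homogeneous varieties}, Comment. Math. Helv. \textbf{78} (2003), 65--100.

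\bibitem[OSS80]{OSS80}
C.~Okonek, M.~Schneider and H.~Spindler, \emph{Vector bundles on complex projective spaces}, Progr. Math. \textbf{3}, Birkh\"auser, 1980.

\bibitem[So78]{So78}
A.~J. Sommese, \emph{Submanifolds of abelian varieties}, Math. Ann. \textbf{233} (1978), 229--256.

\end{thebibliography}

\end{document}
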